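# Free entropy of log-concave and semiconvex matrix models, and a jump of the free Fisher information

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the microstates free entropies $\underline\chi,\chi$ and the non-microstates free entropy $\chi^*$ agree for every limit of unitarily invariant log-concave matrix ensembles. No smoothness, growth, uniform convexity or approximability of the potentials is assumed. The result extends to an explicit range of non-convex potentials. Some restriction is necessary: we give a polynomial potential of degree six for which $\chi<\chi^*$ and the free Fisher information is discontinuous along the free heat flow.

## 1. Introduction

Let $X$ be a self-adjoint $m$-tuple in a tracial von Neumann algebra $(M,\tau)$. Let $S$ be a standard semicircular family free from $X$, and put $X_t=X+\sqrt t\,S$. We write $\chi$ and $\underline\chi$ for the limsup and liminf microstates free entropies [V1]. We write $\chi^*$ for the non-microstates free entropy, $\xi_t$ for the conjugate variables of $X_t$, and $\Phi^*(X_t)=\|\xi_t\|_2^2$ for the free Fisher information [V2].

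### Previous results

Biane, Capitaine and Guionnet [BCG] proved that $\chi\le\chi^*$ always holds.

Dabrowski [D, Theorem A] proved $\underline\chi=\chi=\chi^*$ for Gibbs laws of $\frac12\|x\|_2^2+V$. There $V$ is convex and subquadratic, with a Lipschitz gradient approximable by noncommutative polynomials. For these laws he also proved $\chi(X_t:S)=\chi^*(X_t)$, Hölder continuity of $\Phi^*(X_t)$, and formula (1) below.

Jekel [J1] proved the equality of the three entropies, and Lipschitz continuity of $\Phi^*(X_t)$, for sequences of potentials $V_N$. He assumes $0<c\le\operatorname{Hess}V_N\le C$, with gradients asymptotically approximable by trace polynomials. These are the two equality theorems recorded in the October 2026 account [J2].

In the other direction, [JNVWY] yields tuples with $-\infty=\chi<\chi^*$. OpenAI [O] found an example with $-\infty<\chi<\chi^*$, a semicircular perturbation of a tuple with commutation relations; see also [J2]. Voiculescu asked whether $t\mapsto\Phi^*(X_t)$ is always continuous [V3]. To my knowledge this question has remained open.

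### New results

Let $\mathbb H_N$ be the space of Hermitian $N\times N$ matrices. Put $\operatorname{tr}=\frac1N\operatorname{Tr}$, $\|x\|_2^2=\sum_j\operatorname{tr}(x_j^*x_j)$, and $D_R=\{x:\max_j\|x_j\|\le R\}$.

A **model** for $X$ is a family of random tuples $X^N\in\mathbb H_N^m$, for $N$ in an arbitrary infinite set of integers, such that:

- the law of $X^N$ is invariant under simultaneous unitary conjugation;
- $\operatorname{tr}p(X^N)\to\tau(p(X))$ in probability for every noncommutative polynomial $p$.

For $\kappa\ge0$, a model is **$\kappa$-semiconvex** if $X^N$ has a density $e^{-N^2V_N}$, where $V_N:\mathbb H_N^m\to(-\infty,+\infty]$ and $V_N+\frac\kappa2\|\cdot\|_2^2$ is convex. It is **log-concave** if this holds with $\kappa=0$.

**Theorem 1.** *Suppose $X$ has a model that is either*

*(a) log-concave, or*

*(b) supported in $D_R$ and $\kappa$-semiconvex with $\kappa<(20mR)^{-2}$.*

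*Then the following hold.*

*(i) $\underline\chi(X_t)=\chi(X_t)=\chi^*(X_t)$ for all $t\ge0$. For $t>0$ this value also equals $\underline\chi(X_t:S)$ and $\chi(X_t:S)$.*

*(ii) Let $t>0$ and let $G$ be an independent GUE tuple. The normalized classical entropy and Fisher information of $X^N+\sqrt t\,G$ converge to $\chi^*(X_t)$ and $\Phi^*(X_t)$.*

*(iii) The function $t\mapsto\Phi^*(X_t)$ is locally Lipschitz on $(0,\infty)$, and it is convex in case (a). For all but countably many $u>0$, $\xi_u$ lies in the domain of the closed free difference quotient $\bar\partial$. For $0\le s<t$,*
$$\Phi^*(X_s)=\Phi^*(X_t)+\int_s^t\|\bar\partial\xi_u\|_2^2\,du.\tag{1}$$

*If in case (a) all the functions $V_N-\frac C2\|\cdot\|_2^2$ are concave, then $\Phi^*(X_t)$ is $mC^2$-Lipschitz on $[0,\infty)$.*

The ensembles of [D] are log-concave models. So are those of [J1] after averaging $V_N$ over the unitary group, which preserves the hypotheses there and the limit law.

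Theorem 1 removes uniform convexity, the upper Hessian bound and the approximability assumption. It allows hard constraints and non-convex potentials. The potentials for different $N$ need not be related, and a model along a sparse set of sizes already controls $\underline\chi$, which involves all sizes.

Let $\Sigma_R$ be the compact space of noncommutative laws of $m$-tuples of norm at most $R$. Let $\lambda_x$ denote the law of a matrix tuple $x$.

**Corollary 2.** *Let $V:\Sigma_R\to\mathbb R$ be continuous. Suppose $V(\lambda_x)+\frac\kappa2\|x\|_2^2$ is convex on $D_R$ for every $N$, where $\kappa<(20mR)^{-2}$. Then every maximizer of $\chi-V$ on $\Sigma_R$ satisfies (i) and (iii). With Lebesgue measure normalized as in Section 2,*
$$\lim_{N\to\infty}N^{-2}\log\int_{D_R}e^{-N^2V(\lambda_x)}dx=\max_{\Sigma_R}(\chi-V).$$

For example, one may take $V=\sum_a\operatorname{tr}f_a(\ell_a(x))+\varepsilon\operatorname{tr}p(x)$. Here the $f_a:\mathbb R\to\mathbb R$ are arbitrary convex functions, the $\ell_a$ are real linear forms, $p$ is any self-adjoint polynomial, and $|\varepsilon|\le\varepsilon_0(p,m,R)$.

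**Theorem 3.** *For all large $n$ there are self-adjoint cubic polynomials $P=(P_\alpha)_{\alpha\le n^3}$ in $n$ variables with the following property. Let $(z,z')$ be a standard semicircular family of size $n+n^3$, and let $X=(z,\,z'+P(z))$. Then*
$$-\infty<\underline\chi(X)=\chi(X)<\chi^*(X),$$
*and $t\mapsto\Phi^*(X_t)$ is discontinuous at some $t>0$.*

This $X$ has the model $(G,G'+P(G))$, whose potential is the polynomial $\frac12\|x\|_2^2+\frac12\|y-P(x)\|_2^2$. Conditioned on a large ball $D_R$, the model is $\kappa$-semiconvex for some finite $\kappa$. So Theorem 1(b) is false without a restriction on $\kappa$. Theorem 3 also answers Voiculescu's continuity question negatively, and it shows that $\chi^*$ is not invariant under triangular polynomial changes of variables.

I do not claim that the constant $(20mR)^{-2}$ is optimal, and I do not settle whether $\underline\chi=\chi$ for every tuple.

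### Method and credit

At high noise, polynomial approximation and invariant theory show that equivariant functions of any bounded invariant ensemble are close to noncommutative polynomials. A dimension-free backward uniqueness estimate carries this conclusion down to every positive time.

Lemma 4 is the Rayleigh quotient computation of Klartag and Putterman [KP]. Results like Lemma 5 have been announced by Bizeul and Klartag, as reported in [LS], which also notes the connection with [KP]. I include proofs and claim no novelty for these two lemmas. The use of controlled Brownian motion for entropy lower bounds follows [BCG, D]. The cumulant estimate in Section 8 is an idea of [O], explained in [J2]. The example is modelled on tensor PCA [MR].

## 2. Conventions and standard facts

On $\mathbb H_N^m$, gradients, Hessians, covariances and Lebesgue measure refer to the Euclidean norm $|x|=N\|x\|_2$. A standard Gaussian vector is then a GUE tuple.

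Values of matrix-valued maps are measured in $\|\cdot\|_2$. Thus $|\nabla f|^2=\sum_e\|\partial_ef\|_2^2$, where $e$ runs over a $|\cdot|$-orthonormal basis. If $f$ is $L$-Lipschitz for $\|\cdot\|_2$, then $|\nabla f|^2\le mL^2$.

For $Z$ with density $e^{-W}$, the normalized entropy is $h(Z)=N^{-2}\mathbb EW(Z)$. The normalized Fisher information is $\mathbb E\|\nabla W(Z)\|_2^2$.

In this normalization $\chi=\sup_R\chi_R$, where
$$\chi_R(X)=\inf_{\mathcal O}\limsup_N N^{-2}\log\operatorname{vol}\{x\in D_R:\lambda_x\in\mathcal O\}$$
and $\mathcal O$ runs over moment neighbourhoods of the law of $X$. For $\chi(X_t:S)$, one projects the microstates of $(X_t,S)$ to the first tuple. Underlined versions use $\liminf$. By definition,
$$\chi^*(X)=\frac m2\log2\pi e+\frac12\int_0^\infty\Big(\frac m{1+t}-\Phi^*(X_t)\Big)dt.\tag{2}$$

We use the following facts.

**(F1)** [V2] Let $E_t$ be the conditional expectation onto $W^*(X_t)$. Then $\xi_t=t^{-1/2}E_tS$ for $t>0$, and the free difference quotient of $X_t$ is closable. Each $\|\xi_{t,j}\|_2$ is nonincreasing in $t$, including at $t=0$ if $\xi_0$ exists. The function $\Phi^*(X_t)\in(0,\infty]$ is right-continuous on $[0,\infty)$.

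**(F2)** [MSW] The words in a tuple with finite Fisher information are linearly independent. This applies to $X_t$ for $t>0$.

**(F3)** [AGZ] GUE tuples are asymptotically free from independent bounded tuples. Also $\mathbb P(\|G_j\|>2.1)\le Ce^{-cN}$, and all moments of $\|G_j\|$ are bounded in $N$.

**(F4)** [P] Call $f$ *equivariant* if $f(UxU^*)=Uf(x)U^*$ for all unitaries $U$. Suppose $f$ is also a polynomial of degree $<k$ in the matrix entries. Then $f$ is a linear combination of words of length $<k$, with coefficients that are polynomials in traces of words.

**(F5)** [BGL] A probability density $e^{-W}$ with $W-\frac c2|\cdot|^2$ convex, $c>0$, satisfies $\operatorname{Var}f\le c^{-1}\mathbb E|\nabla f|^2$. The same holds on a compact connected manifold if $\mathrm{Ric}+\nabla^2W\ge c$. For the metric $\operatorname{Tr}A^*A$, the group $SU(N)$ has $\mathrm{Ric}=N/2$ [AGZ].

## 3. Two lemmas on the heat flow

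Let $Z$ be a random vector in $\mathbb R^d$ and $B$ an independent Brownian motion. Let $e^{-W_t}$ be the density of $Y_t=Z+B_t$. For a vector-valued $g$ such that $g(Z)$ has all moments, put $g_t(y)=\mathbb E[g(Z)\mid Y_t=y]$. Differentiating the Gaussian kernel gives
$$\begin{gathered}\nabla W_t(y)=t^{-1}\mathbb E[B_t\mid Y_t=y],\qquad \nabla g_t(y)=t^{-1}\operatorname{Cov}(g(Z),Z\mid Y_t=y),\\ \nabla^2W_t(y)=t^{-1}I-t^{-2}\operatorname{Cov}(Z\mid Y_t=y).\end{gathered}\tag{3}$$

**Lemma 4.** *Suppose $g(Z)\neq0$ in $L^2$. Put $a(t)=\mathbb E|g_t(Y_t)|^2$ and $b(t)=\mathbb E|\nabla g_t(Y_t)|^2$. Then $a>0$ and $a'=-b$. If $\nabla^2W_t\ge c(t)I$ everywhere, then*
$$b'\le-cb,\qquad (b/a)'\le-c\,(b/a).$$

*Proof.* Gaussian convolution is injective, so $a>0$.

Every derivative of $g_t$ or $\nabla W_t$, evaluated at $Y_t$, is a polynomial in $1/t$ and conditional moments of $(g(Z),B_t)$. It therefore has all moments, locally uniformly in $t>0$. This justifies the differentiations and integrations by parts below.

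Put $\Box=\partial_t-\frac12\Delta+\nabla W_t\cdot\nabla$. The heat equation gives $\frac d{dt}\mathbb E\phi_t(Y_t)=\mathbb E\,\Box\phi_t(Y_t)$ and $\Box g_t=0$. Hence
$$\Box|g_t|^2=-|\nabla g_t|^2,\qquad\Box|\nabla g_t|^2=-|\nabla^2g_t|^2-2\langle\nabla^2W_t\nabla g_t,\nabla g_t\rangle.$$
The first identity gives $a'=-b$. With $L=\Delta-\nabla W_t\cdot\nabla$, the integrated Bochner formula turns the second into
$$b'=-\mathbb E|Lg_t|^2-\mathbb E\langle\nabla^2W_t\nabla g_t,\nabla g_t\rangle.$$
Since $b=-\mathbb E\langle g_t,Lg_t\rangle$, Cauchy–Schwarz yields $b'\le-b^2/a-cb$. Both inequalities follow. ∎

**Lemma 5.** *Let $\mu$ be a compactly supported probability measure with density $e^{-W}$, where $W-|x|^2/(2\sigma)$ is convex. Let $f$ be $C^1$, and let $\pi$ be its $L^2(\mu)$-projection onto the polynomials of degree $<k$. Then*
$$\int|f-\pi|^2d\mu\le\frac{4\sigma}k\int|\nabla f|^2d\mu.$$

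*Proof.* Rescale so that $\sigma=1$. Take $Z\sim\mu$ and $g=f-\pi$, and write $\mathcal E=\int|\nabla f|^2d\mu$. By (F5), the law of $Z$ given $Y_t$ has Poincaré constant at most $t/(1+t)$. So (3) gives
$$\nabla^2W_t\ge(1+t)^{-1}I,\qquad\mathbb E|\nabla f_t(Y_t)|^2\le(1+t)^{-2}\mathcal E.$$
By Lemma 4, $(1+t)b/a$ is nonincreasing.

Put $\varepsilon=t^{-1/2}$ and $K(x,y)=\exp(\varepsilon x\cdot y-\varepsilon^2|x|^2/2)$. With $\gamma$ the standard Gaussian measure,
$$a(t)=\int\frac{|\int g(x)K(x,y)\,d\mu(x)|^2}{\int K(x,y)\,d\mu(x)}\,d\gamma(y).$$
The coefficient of $\varepsilon^j$ in $K$ has degree at most $j$ in $x$, so it is orthogonal to $g$ for $j<k$. For $\varepsilon\le1$, Taylor's formula therefore bounds the numerator by $C\varepsilon^{2k}e^{C|y|}$. The denominator is at least $e^{-C-C|y|}$. Thus $a(t)=O(t^{-k})$, with a constant that may depend on $d,\mu,g$.

If $(1+t)b/a\le k'<k$ at some time, this persists at later times and gives $a(t)\ge ct^{-k'}$ for large $t$. That is a contradiction. Hence $(1+t)b/a\ge k$ for all $t$, and
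$$a(t)\le(1+t)^{-k}\|g\|^2.$$
Integration by parts now gives $\int_0^\infty(1+t)^{k/2}b\,dt\le2\|g\|^2$.

As $t\to0$, $f_t(Y_t)\to f(Z)$ and $g_t(Y_t)\to g(Z)$ in $L^2$. Polarizing $a'=-b$ and using Cauchy–Schwarz,
$$\|g\|^2=\langle f,g\rangle=\int_0^\infty\mathbb E\langle\nabla f_t,\nabla g_t\rangle\,dt\le\sqrt{\mathcal E}\int_0^\infty\frac{\sqrt b}{1+t}\,dt\le\sqrt{\mathcal E}\,\sqrt{2/k}\,\sqrt2\,\|g\|.\qquad∎$$

We also use time reversal [HP]. For fixed $u$ there is a Brownian motion $\bar B$, independent of $Y_u$, with
$$Y_t=Y_u-\int_t^u\nabla W_r(Y_r)\,dr+\bar B_{u-t}\qquad(0<t\le u).\tag{4}$$
The heat equation gives $\Box\nabla W_t=0$ and $\Box\nabla^2W_t=-(\nabla^2W_t)^2$. Writing $A_t=\nabla^2W_t(Y_t)$, Itô's formula along (4) yields
$$\mathbb E[\nabla W_t(Y_t)\mid Y_u]=\nabla W_u(Y_u),\qquad\mathbb E[A_t\mid Y_u]=A_u+\mathbb E\Big[\int_t^uA_r^2\,dr\,\Big|\,Y_u\Big].\tag{5}$$

## 4. The score is asymptotically a noncommutative polynomial

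Put $T=(20mR)^2$ and $\mathcal B_t=D_{2.2\sqrt t}$. Let $\Pi_k(y)$ be the orthogonal projection of $M_N(\mathbb C)$ onto the span of the words of length $<k$ in the tuple $y$. Put $\Pi_k^\perp=1-\Pi_k$. These projections act entrywise on tuples and preserve self-adjointness.

### High noise

**Lemma 6.** *Let $x\in D_R$ and $t\ge T$, and let $U$ be Haar distributed on $SU(N)$. Let $e^{-W}$ be the density of $UxU^*+\sqrt t\,G$. Then $\frac1{2t}I\le\nabla^2W\le\frac1tI$ on $\mathcal B_t$, and the complement of $\mathcal B_t$ has probability at most $Ce^{-cN}$.*

*Proof.* The probability bound follows from (F3).

Given the observation $y\in\mathcal B_t$, the density of $U$ is proportional to $\exp\big(\frac Nt\sum_j\operatorname{Tr}(y_jUx_jU^*)\big)$. Along a geodesic $e^{rA}U$ with $\operatorname{Tr}A^*A=1$, the second derivative of the exponent has modulus
$$\frac Nt\Big|\sum_j\operatorname{Tr}\big([A,y_j][A,Ux_jU^*]\big)\Big|\le\frac Nt\cdot4m\cdot2.2\sqrt t\,R\le0.44N.$$
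By (F5), the conditional Poincaré constant is at most $1/(0.06N)$.

If $|v|=1$, the function $U\mapsto N\sum_j\operatorname{Tr}(v_jUx_jU^*)$ is $2R\sqrt{mN}$-Lipschitz. Thus $\operatorname{Cov}(UxU^*\mid y)\le67mR^2I\le\frac t2I$. Now apply (3). ∎

**Proposition 7.** *Let $Z$ be any unitarily invariant random $m$-tuple in $D_R$, and let $t\ge T$. Put $\mathbf Y=(Z+\sqrt t\,G,\sqrt t\,G')$, where $G'$ is a further independent GUE tuple, possibly empty. Every equivariant $C^1$ map $f$ satisfies*
$$\mathbb E\big[\|\Pi_k^\perp(\mathbf Y)f(\mathbf Y)\|_2^2;\ \mathbf Y\in\mathcal B_t\big]\le\frac{8t}k\,\mathbb E\big[|\nabla f(\mathbf Y)|^2;\ \mathbf Y\in\mathcal B_t\big].$$

*Proof.* By conditioning, we may assume that $Z$ is uniform on one orbit. By Lemma 6, the law of $\mathbf Y$ conditioned on the convex set $\mathcal B_t$ satisfies the hypothesis of Lemma 5 with $\sigma=2t$. The best polynomial approximation $\pi$ is unique, hence equivariant. By (F4), $\pi(y)$ lies in the range of $\Pi_k(y)$ for every $y$. ∎

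### All positive times

From here through Section 6, assume (b). Put $Y_t=X^N+B_t$, with density $e^{-W_t}$. Write $\Xi_t=\nabla W_t$ and $I_N(t)=\mathbb E\|\Xi_t(Y_t)\|_2^2$. By (3),
$$\|\Xi_t(y)\|_2\le(\|y\|_2+\sqrt mR)/t.\tag{6}$$

For $t\le T$, (F5) gives $\operatorname{Cov}(X^N\mid Y_t)\le\frac t{1-\kappa T}I$. Hence, for $0<s\le t\le T$,
$$\|\nabla^2W_t\|_{\rm op}\le K:=\frac1{s(1-\kappa T)}.\tag{7}$$
This is the only use of semiconvexity in case (b).

**Proposition 8.** *Fix $s>0$. Let $p_k$ be the tuple of polynomials of degree $<k$ for which $p_k(X_s)$ is closest to $\xi_s$. Then*
$$\lim_{k\to\infty}\limsup_N\mathbb E\|\Xi_s(Y_s)-p_k(Y_s)\|_2^2=0.$$
*For $s\ge T$ this holds for every model supported in $D_R$.*

*Proof.* For fixed $k$, the $\|\cdot\|_2$-norms of all matrices below have fourth moments bounded in $N$. So convergence in probability implies convergence in $L^2$, and events of vanishing probability can be ignored.

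By (F2) and (F3), the Gram matrix of the words of length $<k$ in $Y_s$ converges in probability to an invertible matrix. Hence $\Pi_k(Y_s)B_s/s-p_k(Y_s)\to0$ in $L^2$, by (F1). Conditioning on $Y_s$ gives $\Pi_k(Y_s)\Xi_s(Y_s)-p_k(Y_s)\to0$.

Put $g(y)=\Pi_k^\perp(y)\Xi_s(y)$. It remains to prove
$$\lim_k\limsup_N\mathbb E\|g(Y_s)\|_2^2=0.$$

*Case $s\ge T$.* Let $\Xi_s^O$ be the score conditional on the orbit $O$ of $X^N$. Then $\Xi_s(Y_s)=\mathbb E[\Xi_s^O(Y_s)\mid Y_s]$. By Lemma 6, $|\nabla\Xi_s^O|^2\le m/s^2$ on $\mathcal B_s$. Jensen's inequality and Proposition 7, applied to each orbit, give $\limsup_N\mathbb E\|g(Y_s)\|_2^2\le8m/(sk)$.

*Case $s<T$.* For $t>s$ put $g_t(Y_t)=\mathbb E[g(Y_s)\mid Y_t]$, and define $a(t),b(t)$ as in Lemma 4. Note that $a\le\mathbb E\|g(Y_s)\|_2^2\le a_0:=m/s$.

*Step 1: $a(T)$ is small.* Let $w$ be a word of length $<k$. By (F4), $\mathbb E[w(Y_T)\mid Y_s]$ lies in the range of $\Pi_k(Y_s)$. So the inner product of $w(Y_T)$ with each entry of $g(Y_s)$ has conditional mean zero given $Y_s$. By the Gaussian Poincaré inequality, its second moment is $O(N^{-2})$.

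The Gram matrix of the words in $Y_T$ has an invertible limit. Hence $\Pi_k(Y_T)g(Y_s)\to0$, and so $\Pi_k(Y_T)g_T(Y_T)\to0$ in $L^2$.

Lemma 4 and (7) give $b'\le Kb$ and $\int_s^Tb\le a_0$. Thus $b(T)\le e^{KT}a_0/(T-s)$. Proposition 7, applied to the equivariant map $g_T$, now yields
$$\limsup_Na(T)\le C/k,$$
with $C$ independent of $k$.

*Step 2: backward uniqueness.* Fix $u\in(s,T)$. By Lemma 4, $e^{-Kt}b/a$ is nonincreasing, and $b/a=-(\log a)'$. Comparing the integrals of $b/a$ over $(s,u)$ and $(u,T)$ gives
$$\log\frac{a(u)}{a(T)}\le\Lambda\log\frac{a_0}{a(u)},\qquad\Lambda=\frac{Te^{KT}}{u-s}.$$
Thus $a(u)^{1+\Lambda}\le a_0^\Lambda a(T)$, and $\lim_k\limsup_Na(u)=0$.

*Step 3: return to time $s$.* The map $\Xi_s$ is $K$-Lipschitz. Therefore
$$\begin{aligned}\mathbb E\|g(Y_s)\|_2^2&=\mathbb E\langle g(Y_s),\Xi_s(Y_s)\rangle\\&\le\mathbb E\langle g_u(Y_u),\Xi_s(Y_u)\rangle+K\sqrt{a_0m(u-s)}\\&\le C\sqrt{a(u)}+C\sqrt{u-s},\end{aligned}$$
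with $C$ independent of $N,k,u$. Let $N\to\infty$, then $k\to\infty$, then $u\downarrow s$. ∎

**Proof of (ii).** Proposition 8 gives $I_N(t)\to\Phi^*(X_t)$. De Bruijn's identity reads
$$h(Y_t)=\frac m2\log2\pi e+\frac12\int_0^\infty\Big(\frac m{1+u}-I_N(t+u)\Big)du.\tag{8}$$
We have $m^2/\mathbb E\|Y_t\|_2^2\le I_N(t)\le m/t$. Dominated convergence and (2) give $h(Y_t)\to\chi^*(X_t)$. ∎

## 5. Proof of (i)

By [BCG], it suffices to bound the liminf entropies from below. We use two elementary facts.

**(E1)** Let $Z$ have finite entropy, let $Z,v$ have finite second moments, and let $G$ be independent of $(Z,v)$. Then $Z'=Z+\sqrt\delta\,G-\delta v$ satisfies
$$h(Z')\ge h(Z)-\tfrac\delta2\mathbb E\|v\|_2^2.$$

Indeed, $h(Z')=h(Z)+h(Z'\mid Z)-h(Z\mid Z')$. Here $h(Z'\mid Z)\ge\frac m2\log2\pi e\delta$, while
$$h(Z\mid Z')\le h(Z-Z')\le\tfrac m2\log\big(2\pi e(\delta+\delta^2\mathbb E\|v\|_2^2/m)\big).$$

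**(E2)** If $\mathbb E\|Z^N\|_2^2$ is bounded and $\eta_N=\mathbb P(Z^N\notin\Gamma_N)\to0$, then
$$\liminf N^{-2}\log\operatorname{vol}\Gamma_N\ge\liminf h(Z^N).$$

Indeed, splitting according to the event $Z^N\in\Gamma_N$ gives
$$h(Z^N)\le N^{-2}\log2+(1-\eta_N)N^{-2}\log\operatorname{vol}\Gamma_N+\eta_N\tfrac m2\log(C/\eta_N).$$

**The range $t\ge T$.** Taking direct sums of samples of the model and padding with zeros, we obtain deterministic $x^N\in D_R$, for **every** $N$, converging in moments to $X$. We call $Ux^NU^*$ the *orbit model*, and put $\tilde Y_t=Ux^NU^*+\sqrt t\,G$.

For $t\ge T$, Proposition 8 and (8) apply to this model. So $h(\tilde Y_t)\to\chi^*(X_t)$ along all $N$. By (F3) and (E2), $\underline\chi(X_t:S)\ge\chi^*(X_t)$.

**The range $0<t<T$.** Put
$$\mathcal J=\int_t^T\Phi^*(X_u)\,du=2\chi^*(X_T)-2\chi^*(X_t).$$
We extract a polynomial control from the given model and then use it in every size.

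*Step 1: discretization.* Fix $s\in(0,t)$. Choose a partition $T=t_0>\dots>t_L=s$ with $t_l=t$, steps $\delta_i=t_i-t_{i+1}$, and mesh $\delta\le1$. Let $G_1,\dots,G_L$ be the normalized increments of $\bar B$ in (4), with $u=T$. Define
$$Z_0=Y_T,\qquad v_i=\Xi_{t_i}(Z_i),\qquad Z_{i+1}=Z_i+\sqrt{\delta_i}\,G_{i+1}-\delta_iv_i.$$

By (5), Lemma 4 and (7), for $u\in[t_{i+1},t_i]$,
$$\mathbb E\|\Xi_u(Y_u)-\Xi_{t_i}(Y_{t_i})\|_2^2=I_N(u)-I_N(t_i)\le mK^2\delta.$$
So the $L^2$ errors $e_i=(\mathbb E\|Z_i-Y_{t_i}\|_2^2)^{1/2}$ satisfy $e_{i+1}\le(1+K\delta_i)e_i+\delta_iK\sqrt{m\delta}$. With $C$ independent of $N$ and $\delta$, we obtain
$$e_i\le C\sqrt\delta,\qquad\sum_{i<l}\delta_i\mathbb E\|v_i\|_2^2\le\int_t^TI_N+C\sqrt\delta.$$

*Step 2: polynomial controls.* Each $v_i$ is a smooth equivariant function of $(Y_T,G_1,\dots,G_i)$, with Lipschitz constant independent of $N$. Put $v_i'=\Pi_k(Y_T,G_1,\dots,G_i)v_i$. By Proposition 7 and (6), we may fix $k$ so that $\limsup_N\mathbb E\|v_i-v_i'\|_2^2\le\delta$ for all $i$.

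Put $Z_i'=Y_T+\sum_{j<i}(\sqrt{\delta_j}\,G_{j+1}-\delta_jv_j')$. The nonnegative variable
$$F_N=\sum_{i<l}\delta_i\|v_i'\|_2^2+\delta^{-1/2}\big(\|Z_l'-Y_t\|_2^2+\|Z_L'-Y_s\|_2^2\big)$$
satisfies $\limsup_N\mathbb EF_N\le\mathcal J+C\sqrt\delta$. By Markov's inequality, the event $F_N\le\mathcal J+2C\sqrt\delta$ has probability bounded away from zero for large $N$.

We can therefore choose one outcome in this event for each large $N$ so that:

- the operator norms of $X^N,Y_s,Y_t,Y_T,G_i$ stay bounded;
- the moments of $(X^N,Y_s,Y_t)$ and of $(Y_T,G_1,\dots,G_L)$ converge to the limits given by (F3).

The second limit is $\mathbf X=(X_T,S^1,\dots,S^L)$, where the $S^i$ are free semicircular families, free from $X_T$. By (6) and (F2), the coefficients of the $v_i'$ in the basis of words stay bounded.

Pass to a subsequence along which these coefficients and all joint moments converge. We obtain self-adjoint polynomial tuples $q_i(y,g_1,\dots,g_i)$. Put
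$$Q_i=y+\sum_{j<i}\big(\sqrt{\delta_j}\,g_{j+1}-\delta_jq_j\big).$$
Given $\varepsilon>0$, choose first $s$ and then $\delta$ small. The bound on $F_N$ passes to the limit. In a tracial algebra containing copies of $\mathbf X$ and of $(X_t,X)$, it gives
$$\sum_{i<l}\delta_i\|q_i(\mathbf X)\|_2^2\le\mathcal J+\varepsilon,\qquad\|(Q_l(\mathbf X),Q_L(\mathbf X))-(X_t,X)\|_2\le\varepsilon.\tag{9}$$

*Step 3: all sizes.* For every $N$ let $\mathbf Y=(\tilde Y_T,G_1,\dots,G_L)$, with fresh independent GUE tuples. Applying (E1) $l$ times and using (9),
$$\liminf_Nh(Q_l(\mathbf Y))\ge\chi^*(X_T)-\tfrac12(\mathcal J+\varepsilon)=\chi^*(X_t)-\varepsilon/2.$$

Let $\phi_r$ denote spectral truncation to $[-r,r]$. It is the nearest-point projection, for $\|\cdot\|_2$, onto the operator norm ball. Take $r=R+2\sqrt t$ and one more GUE tuple $G'$, and put
$$\hat Z=\phi_r(Q_l(\mathbf Y))+\sqrt\varepsilon\,G',\qquad\hat X=\phi_R(Q_L(\mathbf Y)).$$
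By (9), $\lim_N\mathbb E\|Q_l(\mathbf Y)-\phi_r(Q_l(\mathbf Y))\|_2^2\le\varepsilon^2$. So (E1) with $\delta=\varepsilon$ gives
$$\liminf_Nh(\hat Z)\ge\chi^*(X_t)-\varepsilon.$$

With probability tending to one, $(\hat Z,\hat X)$ has norm at most $r+3\sqrt\varepsilon$. It converges in moments to a pair within $L^2$-distance $\varepsilon+\sqrt{m\varepsilon}$ of $(X_t,X)$.

Fix a moment neighbourhood of $(X_t,S)$. For small $\varepsilon$, the law of $(\hat Z,(\hat Z-\hat X)/\sqrt t)$ lies in it with probability tending to one. By (E2), $\underline\chi(X_t:S)\ge\chi^*(X_t)$.

**The case $t=0$.** Fix a moment neighbourhood of $X$. For small $t$ and $\varepsilon$, the tuple $\frac R{r+3\sqrt\varepsilon}\hat Z$ is a corresponding microstate in $D_R$, with probability tending to one. The scaling changes the entropy by $m\log\frac R{r+3\sqrt\varepsilon}$, which tends to $0$. Hence
$$\underline\chi_R(X)\ge\lim_{t\downarrow0}\chi^*(X_t)=\chi^*(X).\tag{10}$$
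This proves (i). ∎

## 6. Proof of (iii)

Work on a compact interval in $(0,T]$ with the given model, or on a compact interval in $[T,\infty)$ with the orbit model. In both cases $\mathbb E\|A_t\|_{\rm op}^3\le K_1^3$, uniformly in $N$ and $t$. In the first case this is (7). In the second it follows from Lemma 6, since (3) gives $\|A_t\|_{\rm op}=O(N^2)$ on the exceptional event.

Put $\beta_N(t)=\mathbb E|\nabla\Xi_t(Y_t)|^2=N^{-2}\mathbb E\|A_t\|_{\rm HS}^2$. By (5) and Lemma 4, $-I_N'=\beta_N\le mK_1^2$. This proves that $\Phi^*(X_t)$ is locally Lipschitz.

For $t<u$, (5) and Hölder's inequality give
$$N^{-2}\mathbb E\|A_t-A_u\|_{\rm HS}^2\le\beta_N(t)-\beta_N(u)+2mK_1^3(u-t).\tag{11}$$
So $\beta_N(t)-2mK_1^3t$ is nonincreasing. By Helly's theorem we may pass to a subsequence on which $\beta_N\to\beta$ pointwise, with $\beta$ continuous off a countable set. Then $\Phi^*(X_s)-\Phi^*(X_t)=\int_s^t\beta$.

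Fix an interior continuity point $t$ of $\beta$, and put
$$\|f\|_H^2=\mathbb E\|f(Y_t)\|_2^2+\mathbb E|\nabla f(Y_t)|^2.$$
For $u>t$, let $\mathsf Pf(y)=\mathbb Ef(y+B_{u-t})$. We approximate $\Xi_t$ in three steps.

1. By Jensen's inequality and (11), $\limsup_N\|\Xi_t-\mathsf P\Xi_u\|_H\to0$ as $u\downarrow t$.

2. Gaussian integration by parts and Bessel's inequality give $\|\mathsf Pf\|_H^2\le(1+\frac1{u-t})\mathbb E\|f(Y_u)\|_2^2$. By Proposition 8 at time $u$, $\limsup_N\|\mathsf P\Xi_u-\mathsf Pp_k\|_H\to0$ as $k\to\infty$.

3. By Wick's formula, $\mathsf Pp_k$ is a linear combination of words whose coefficients are fixed polynomials in $1/N$ and normalized traces. In every $L^p$, these coefficients converge to constants and their gradients are $O(1/N)$. So $\|\mathsf Pp_k-q\|_H\to0$ for a fixed tuple $q$ of noncommutative polynomials.

Thus there are polynomial tuples $q_j$ with $\lim_j\limsup_N\|\Xi_t-q_j\|_H=0$.

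For one matrix variable, $\sum_e eze=\operatorname{tr}(z)1$. It follows that $\mathbb E|\nabla q(Y_t)|^2\to\|\partial q(X_t)\|_2^2$ for every polynomial $q$. So $q_j(X_t)$ is Cauchy in the graph norm of $\partial$. Its $L^2$ limit is $\xi_t$, by Proposition 8. Hence $\xi_t\in\operatorname{Dom}\bar\partial$ and $\|\bar\partial\xi_t\|_2^2=\beta(t)$.

This proves (1) for $s>0$, and right-continuity gives $s=0$. ∎

## 7. Case (a) and Corollary 2

**Lemma 9.** *For a log-concave model there is $R$ with $\mathbb P(X^N\in D_R)\to1$.*

*Proof.* Since $\|X^N\|_2$ is tight, Borell's lemma for log-concave measures gives $\mathbb E\|X^N\|_2^2\le C_0^2$.

Let $H$ be one matrix of the tuple. For a unit vector $v$ put $\zeta_v=(1-vv^*)Hv$. This vector is log-concave and rotation invariant in $v^\perp\cong\mathbb R^d$, where $d=2N-2$. Also $\mathbb E|\zeta_v|^2\le C_0^2$.

Thus $|\zeta_v|$ has a density $f(r)=r^{d-1}\psi(r)$ with $\psi$ log-concave. Let $r_*$ be its mode. Since $f$ increases on $[0,r_*]$, we have $r_*\le2\mathbb E|\zeta_v|\le2C_0$.

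Beyond $r_*$, the slope of $\log\psi$ is at most $-(d-1)/r_*$. So $f(r)\le2^{d-1}e^{-5(d-1)}f(r/2)$ for $r\ge10r_*$. Integrating,
$$\mathbb P(|\zeta_v|>20C_0)\le2^de^{-5(d-1)}.$$

Let $\Delta$ be half the diameter of the spectrum of $H$. Adding a scalar to $H$ does not change $\zeta_v$. It follows that $\max_v|\zeta_v|=\Delta$ and that $v\mapsto\zeta_v$ is $3\Delta$-Lipschitz. A union bound over a $\frac16$-net of size at most $13^{2N}$ gives $\mathbb P(\Delta>40C_0)\to0$. Finally, $\|H\|\le|\operatorname{tr}H|+2\Delta$. ∎

Conditioning on $D_R$ gives a model as in (b), with $\kappa=0$. This proves (i), the local Lipschitz bound and (1) in case (a).

To obtain (ii) for the unconditioned model, note that (3) gives
$$tI_N(t)=\sup_f\mathbb E\big[2\langle G,f(Y_t)\rangle-\|f(Y_t)\|_2^2\big],\qquad Y_t=X^N+\sqrt t\,G.$$
The optimizer $\mathbb E[G\mid Y_t]$ has bounded fourth moment. So restricting to $\|f\|_2\le L$ changes the supremum by $O(L^{-2})$. For such $f$, conditioning on $X^N\in D_R$ changes the expectation by $o(1)$, uniformly in $f$. The two Fisher informations therefore have the same limit, and (8) handles the entropy.

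By Prékopa's theorem $W_t$ is convex. So $\beta_N$ is nonincreasing by Lemma 4, and $I_N$ and its limit are convex.

An upper bound on the Hessian of the potential is preserved by convolution, since mixtures of log-convex functions are log-convex. Under the last hypothesis of Theorem 1 we therefore have $|I_N'|\le mC^2$. Together with right-continuity at $0$, this completes the proof of Theorem 1. ∎

**Proof of Corollary 2.** On $\Sigma_R$ we have $\chi=\chi_{R'}$ for $R'>R$ [V1]. Scaling and upper semicontinuity give $\chi=\chi_R$ there. So the maximum of $\chi-V$ is attained and finite. Let $\lambda$ be any maximizer, and put
$$\tilde V(\nu)=V(\nu)+\sum_w\varepsilon_w|\nu(w)-\lambda(w)|^2,$$
where $w$ runs over all words.

On $D_R$, each function $\operatorname{tr}w(x)$ has first and second derivatives bounded for $\|\cdot\|_2$, uniformly in $N$. For small enough $\varepsilon_w>0$, $\tilde V$ therefore satisfies the hypotheses of the corollary with a slightly larger $\kappa$. Moreover, $\lambda$ is the unique maximizer of $\chi-\tilde V$.

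For closed $F\subset\Sigma_R$, compactness and the definition of $\chi_R$ give
$$\limsup_NN^{-2}\log\int_{\{x\in D_R:\lambda_x\in F\}}e^{-N^2\tilde V(\lambda_x)}dx\le\max_F(\chi-\tilde V),$$
with equality for $F=\Sigma_R$. Along a subsequence realizing the limsup for $F=\Sigma_R$, the Gibbs measures of $\tilde V$ therefore form a model for $\lambda$. So Theorem 1 applies.

The same upper bound holds for $V$. By (10), the liminf of the free energy of $V$ is at least $\underline\chi_R(\lambda)-V(\lambda)=\chi(\lambda)-V(\lambda)$. ∎

## 8. Proof of Theorem 3

For a standard semicircular family, the *Wick word* with indices $c_1,\dots,c_r$ is the polynomial corresponding to $e_{c_1}\otimes\dots\otimes e_{c_r}$ in the full Fock space. Wick words are orthonormal. Their mixed moments, also with variables free from the family, are given by the usual sum over noncrossing partitions [NS], omitting partitions that pair two letters of one Wick word.

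Let $m=n+n^3$ and $M=W^*(z,z',S)$. The cubic Wick words in $z$ are
$$H_{ijk}=z_iz_jz_k-\delta_{ij}z_k-\delta_{jk}z_i.$$
Their span is closed under adjoints. Let $(P_\alpha(z))$ be an orthonormal basis of it consisting of self-adjoint elements, and let $X=(z,z'+P(z))$. The entries of $X$ are centered and orthogonal. Their variances $\sigma_a$ equal $1$ for the first $n$ entries and $2$ for the others.

The map $(x,y)\mapsto(x,y+P(x))$ preserves volume and has a polynomial inverse. Hence, as in [V1],
$$\underline\chi(X)=\chi(X)=\chi(z,z')=\tfrac m2\log2\pi e.$$

Put $t_*=n^{9/5}$. Asymptotic notation below refers to $n\to\infty$.

### Step 1: Fisher information at large times

Let $\mathsf k_r$ be the tensor of $r$-th free cumulants of $X_t$. For $r\ge3$ it equals that of $(z,P(z))$. Its $\ell^2$ norm is unchanged by the unitary change of basis from $(P_\alpha)$ to $(H_{ijk})$.

Fix $r$ Wick word lengths in $\{1,3\}$, with sum $L$. The corresponding cumulant tensor is a sum over the admissible noncrossing pairings that connect all $r$ words. There are at most $2^L$ of them. Each contributes a $0$–$1$ tensor with $n^{L/2}$ nonzero entries, so the squared norm is at most $(4\sqrt n)^L$. Summing over the choices of lengths,
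$$\|\mathsf k_r\|^2\le(4\sqrt n+64n^{3/2})^r\le(68n^{3/2})^r\qquad(r\ge3).$$

For a word $p$ and $c=(c_1,\dots,c_r)$, put
$$D_cp=\sum_{p=p_0x_{c_1}p_1\cdots x_{c_r}p_r}\ \prod_{i=0}^r\tau(p_i(X_t)).$$
Let $S_{[c]}$ be the Wick word in $S$ with indices $c$. Then
$$\tau(X_{t,a}\,p(X_t))=\sum_{r\ge1}\sum_c\mathsf k_{r+1}(a,c)\,D_cp,\qquad\tau(S_{[c]}^*\,p(X_t))=t^{r/2}D_cp.$$
The first identity is the moment–cumulant formula, sorted by the block of the first letter. The second holds because each letter of $S_{[c]}^*$ must pair with a letter of $p$.

For $t\ge t_*$ and large $n$, we conclude that
$$X_{t,a}=E_t\sum_{r\ge1}t^{-r/2}\sum_c\mathsf k_{r+1}(a,c)\,S_{[c]}^*,$$
with the series converging in $L^2$. The term $r=1$ contributes $(\sigma_a+t)\xi_{t,a}$. Since $\tau(\xi_{t,a}X_{t,a})=1$,
$$\sum_a\Big(\|\xi_{t,a}\|_2^2-\frac1{\sigma_a+t}\Big)=\sum_a\Big\|\xi_{t,a}-\frac{X_{t,a}}{\sigma_a+t}\Big\|_2^2\le\sum_{r\ge3}\frac{\|\mathsf k_r\|^2}{t^{r+1}}\le\frac{Cn^{9/2}}{t^4}.\tag{12}$$
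Each summand on the left is nonnegative.

### Step 2: the entropy gap

Each of the last $n^3$ entries of $X_t$ has the form $P_\alpha(z)+\sqrt{1+t}\,c_\alpha$. Here $(c_\alpha)$ is a standard semicircular family, free from $z$ and from the first $n$ entries of $S$. The conjugate variable of this entry is $(1+t)^{-1/2}E_tc_\alpha$, of squared norm at most $1/(1+t)$.

At $t=0$ the conjugate variables are the cyclic derivatives of the potential, by integration by parts in the matrix model. Writing $\partial_iP_\alpha=\sum p'\otimes p''$, this gives
$$\xi_{0,i}=z_i-\sum_\alpha\sum p''(z)\,z'_\alpha\,p'(z)\qquad(i\le n).$$
By freeness and $\sum_i\|\partial_iP_\alpha\|_2^2=3$, we get $\sum_{i\le n}\|\xi_{0,i}\|_2^2=n+3n^3$. By (F1), $\sum_{i\le n}\|\xi_{t,i}\|_2^2\le\min(4n^3,n/t)$.

Insert these bounds into (2) for $t\le t_*$, and use (12) for $t\ge t_*$:
$$2\big(\chi^*(X)-\chi(X)\big)\ge n^3\log\frac{2+t_*}{1+t_*}-\int_0^{t_*}\min\Big(4n^3,\frac nt\Big)dt-o(1).$$
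The first term is $(1+o(1))n^{6/5}$, and the integral is $O(n\log n)$. So $\chi(X)<\chi^*(X)$ for large $n$.

### Step 3: a uniform noise bound

Apply to $(c_\alpha)$ the unitary matrix that turns $(P_\alpha)$ into $(H_{ijk})$, and call the result $(c_{ijk})$. Then
$$H_{ijk}+\sqrt{1+t}\,c_{ijk}\in W^*(X_t).\tag{13}$$
We claim that for all contractions $u_k,v_j,w_i\in M$,
$$\Big|\sum_{i,j,k}\tau(c_{ijk}u_kv_jw_i)\Big|\le8n^2.\tag{14}$$

Replace the semicircular generators of $M$ by independent $N\times N$ GUE matrices, and let $C_{ijk}$ correspond to $c_{ijk}$. Consider the Gaussian process $\mathcal Z_\theta=\operatorname{Re}\sum\operatorname{tr}(C_{ijk}u_kv_jw_i)$, indexed by tuples $\theta=(u,v,w)$ of matrix contractions. Its increments satisfy
$$\mathbb E|\mathcal Z_\theta-\mathcal Z_{\theta'}|^2\le N^{-2}\sum_{i,j,k}\|u_kv_jw_i-u_k'v_j'w_i'\|_2^2\le3n^2N^{-2}\|\theta-\theta'\|_2^2.$$
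The index set lies in a Euclidean ball of radius $\sqrt{3n}$ and real dimension $6nN^2$. The Sudakov–Fernique inequality gives
$$\mathbb E\sup_\theta\mathcal Z_\theta\le\frac{\sqrt3\,n}N\sqrt{3n}\,\sqrt{6nN^2}\le8n^2.$$

By Kaplansky's density theorem, it suffices to prove (14) for contractions that are polynomials in the generators. Evaluate them on the GUE matrices and truncate their singular values at $1$. As $N\to\infty$, the truncation error tends to zero in $L^2$. Passing to the limit bounds the real part of the sum in (14). Multiplying $w$ by a phase gives the claim.

### Step 4: the jump

Put $q(t)=\frac1n\sum_{i\le n}\|E_tz_i\|_2^2$. Since $\xi_{t,i}=(X_{t,i}-E_tz_i)/t$,
$$\frac1n\sum_{i\le n}\|\xi_{t,i}\|_2^2-\frac1{1+t}=\frac1{t^2}\Big(q(t)-\frac1{1+t}\Big).\tag{15}$$
The left side is nonnegative, so $q(t)>\frac12$ for $t<1$. By (12), $q(t_*)=O(n^{-1/10})$.

We show that for large $n$, the function $q$ never equals $\frac12$ on $(0,t_*]$. Suppose instead that $q(t)=\frac12$ for some $t=t(n)\le t_*$, for infinitely many $n$.

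Call an $n$-tuple $u$ in $M$, depending on $n$, *visible* if
$$\max_i\|u_i\|=O(1)\qquad\text{and}\qquad\frac1n\sum_i\|u_i-E_tu_i\|_2^2=o(1).$$
Put $\Psi(u,v)=n^{-2}\sum_{j,k}z_jz_ku_kv_j$.

**Claim.** *If $u$ and $v$ are visible, then so is $(z_i\Psi(u,v))_i$.*

Replacing $u,v$ by $E_tu,E_tv$ changes $\Psi(u,v)$ by $o(1)$ in $L^2$. So assume their entries lie in $W^*(X_t)$. Put
$$y_i=n^{-2}\sum_{j,k}H_{ijk}u_kv_j,\qquad w_i=(y_i-E_ty_i)^*.$$
Then $\|y_i-z_i\Psi(u,v)\|=O(1/n)$ and $\|w_i\|=O(1)$. Since $w_i$ is orthogonal to $W^*(X_t)$, (13) and (14) give
$$\sum_i\|w_i\|_2^2=\sum_i\tau(y_iw_i)=-\frac{\sqrt{1+t}}{n^2}\sum_{i,j,k}\tau(c_{ijk}u_kv_jw_i)=O(n^{9/10}).$$
This proves the claim.

Apply the claim with $u=v=E_tz$, and put $b=\Psi(E_tz,E_tz)$. Then $(z_ib)_i$ is visible, and so is its adjoint $(b^*z_i)_i$. The element $d=\frac1n\sum_kz_kE_tz_k$ has trace $q(t)=\frac12$. By traciality, $\tau(b)=\tau(dd^*)\ge\frac14$. Hence $\tau(bb^*)\ge\frac1{16}$.

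Apply the claim again, with $u_k=z_kb$ and $v_j=b^*z_j$. Then $(z_ib')_i$ is visible, where
$$b'=\Theta(\Theta(1)\,bb^*),\qquad\Theta(x)=\frac1n\sum_jz_jxz_j.$$

Identify $L^2(M)$ with the full Fock space. Let $\ell_j,r_j$ be the left and right creation operators of $z_j$, and let $P_\Omega$ be the vacuum projection. Since $\ell_j^*r_j=r_j\ell_j^*+P_\Omega$,
$$\Theta-P_\Omega=\frac1n\sum_j\big(\ell_jr_j+\ell_j^*r_j^*+\ell_jr_j^*+r_j\ell_j^*\big).$$
This operator has norm at most $(2\sqrt n+2)/n$. Therefore $\|b'-\tau(bb^*)1\|_2=o(1)$.

Since $\tau(bb^*)\ge\frac1{16}$, the tuple $z$ is itself visible. This says that $q(t)=1-o(1)$, contradicting $q(t)=\frac12$.

So for large $n$, $q$ passes from above $\frac12$ to below $\frac12$ without taking that value. It is therefore discontinuous at some $t>0$. By (15), so is $\sum_{i\le n}\|\xi_{t,i}\|_2^2$. Every $\|\xi_{t,a}\|_2^2$ is nonincreasing, so jumps cannot cancel. Hence $\Phi^*(X_t)$ is discontinuous. ∎
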